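\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Existence of calibrated local stochastic volatility models and associated nonlocal stochastic Fokker--Planck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the McKean--Vlasov equation defining a calibrated local stochastic volatility model has a strong solution on every finite time interval. The variance process may be non-Markovian and unbounded, and it need not be bounded away from zero. We ask only that the volatility and its inverse be H\"older continuous with sufficiently many moments. Every correlation in $(-1,1)$ is allowed, and there is no smallness condition. The lognormal SABR, Bergomi and rough Bergomi volatilities are covered for all values of their parameters. The conditional density of the log-price solves a stochastic PDE whose noise coefficient depends on the law of the solution. Following an idea of Buckdahn, Li and Xing, we test this density against suitable random variables, which removes the stochastic integral. The entropies of the resulting deterministic functions control the gradient of the leverage function.
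\end{abstract}

\section{Introduction}

Local volatility models go back to Dupire \cite{Du}. For the logarithm of the price they read
\begin{equation}\label{LV}
dX^*_t=-\tfrac12\sigma^2(t,X_t^*)\,dt+\sigma(t,X_t^*)\,dW_t,\qquad X_0^*=x_0,
\end{equation}
and $\sigma$ is chosen so that the laws of $X_t^*$ reproduce the market prices of European options. Local stochastic volatility (LSV) models \cite{Li} aim at the same laws with more realistic dynamics. They replace $\sigma(t,X_t^*)$ by $L(t,X_t)\sqrt{V_t}$, where $V$ is a given variance process and $L$ is a deterministic leverage function. By Gy\"ongy's theorem \cite{Gy}, the natural choice is $L^2(t,X_t)E[V_t|X_t]=\sigma^2(t,X_t)$. This leads to the McKean--Vlasov equation
\begin{equation}\label{LSV}
dX_t=-\frac12\,\sigma^2(t,X_t)\frac{V_t}{E[V_t|X_t]}\,dt+\sigma(t,X_t)\sqrt{\frac{V_t}{E[V_t|X_t]}}\,dW_t,\qquad X_0=x_0 .
\end{equation}
It is routinely solved numerically, for instance by the particle method of Guyon and Henry-Labord\`ere \cite{GH}. Whether it has a solution is a long-standing open problem, see \cite{GH,JZ,LSZ}. The conditional expectation is not a Wasserstein-continuous function of the joint law, so the usual mean-field theory does not apply.

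Several special cases are known. Abergel and Tachet \cite{AT} solved the associated PDE for short times and small perturbations of a constant variance. Jourdain and Zhou \cite{JZ} obtained weak solutions for finitely many volatility regimes, under a condition on their range, and Mustapha \cite{Mu} proved strong well-posedness in a finite-valued setting. Lacker, Shkolnikov and Zhang \cite{LSZ} constructed stationary solutions of a related equation with independent noises. Djete \cite{Dj} proved existence for diffusion factors under restrictions on their coefficients. In all these results $V$ is a function of a finite-dimensional factor and is bounded from above and away from zero. Regularised and time-discrete versions of \eqref{LSV} are studied in \cite{BBBS,FJWZ}. This account reflects the literature on \eqref{LSV} known to us, which ends in 2025.

Our method comes from a different subject. In their work on mean-field backward doubly stochastic equations, Buckdahn, Li and Xing \cite{BLX} study a random field $u$ through the deterministic functions $E[u\cdot\eta]$, for suitable random variables $\eta$. They also allow a purely law-dependent term in the noise coefficient with an arbitrary Lipschitz constant. No smallness is needed there, because the rest of the equation can be estimated first and this term afterwards.

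In this paper we use these two devices to construct a strong solution of \eqref{LSV} (Theorem \ref{main}). Let $B$ be the part of $W$ that belongs to the filtration of the variance, and let $\rho$ be the correlation. As in \cite{BBFP} we condition on that filtration. With $\ell=L^2$, the conditional density $p$ of $X$ solves
\begin{equation}\label{SPDE}
dp=\tfrac12(\partial_{xx}+\partial_x)(V\ell p)\,dt-\rho\,\partial_x(\sqrt{V\ell}\,p)\,dB,\qquad \ell=\sigma^2\,\frac{E[p]}{E[Vp]} .
\end{equation}
The entropy of $p$ dissipates $\partial_x(\ell p)$. However, the It\^o correction contains $|\partial_x\ell|^2$, which is of the same order, so a direct estimate needs a smallness condition. We therefore test $p$ against processes $\eta^i$ of finite variation which locate $V$ up to an error $\eps$. The functions $E[\eta^ip]$ solve equations without noise. Two of their entropies together control $\partial_x\ell$, up to $\eps^2$ times the dissipation of $p$. The entropy of $p$ can then absorb the It\^o correction, however large it is.

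A second difficulty is to approximate \eqref{LSV} without destroying this structure. We do so by a variational inequality for $\log\ell$ on a translation-invariant convex set. Entropy estimates are a standard tool for cross-diffusion systems \cite{Ju}. We also use Minty's monotonicity argument \cite{Mi}, the Yamada--Watanabe functions \cite{YW}, and maximal functions as in \cite{CDL,CJ}.

Section 2 contains the assumptions and some preliminary facts. Section 3 gives the entropy relations for the conditional density. In Section 4 we solve \eqref{LSV} for step variance processes with finitely many values. Section 5 provides an estimate which is uniform over such processes, and Section 6 proves the main theorem. The Appendix justifies the entropy calculus (A.1) and contains two convergence lemmas (A.2).

\section{Preliminaries}

Fix $T>0$ and $x_0\in\R$. Let $\mathbb G=(\G_t)$ be a filtration satisfying the usual conditions, $B$ a $\mathbb G$-Brownian motion, and $\bar B$ a Brownian motion independent of $\G_T$. Let $\mathbb F$ be the usual augmentation of the filtration generated by $\mathbb G$ and $\bar B$. Given a $\mathbb G$-progressive process $\rho$ with $|\rho|\le\rho_0<1$, we put
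$$dW=\rho\,dB+\sqrt{1-\rho^2}\,d\bar B,\qquad \theta:=1-\rho_0^2 .$$

A prime denotes $\partial_x$ and a dot $\partial_t$. We write $\int$ for the integral in $x$ over $\R$, and $\iint$ for the integral over $(0,T)\times\R$. A quotient with a density in the denominator is set to zero where the density vanishes. We write $[a]_r$ for the truncation of $a$ to $[-r,r]$.

For $f\ge0$ the Fisher information is $I(f):=\int|f'|^2/f=4\|(\sqrt f)'\|_2^2$, with the value $+\infty$ unless $\sqrt f\in H^1$. It is convex, homogeneous of degree one, and lower semicontinuous under weak convergence of measures. We use the elementary bounds
\begin{gather}
\|f\|_\infty\le\|f'\|_1\le(\|f\|_1I(f))^{1/2},\label{sup}\\
-\log2-\int|x|f\le\int f\log f\le\sqrt{I(f)}\qquad\text{if }\int f=1,\label{ent}\\
f(1+|\log f|)^2\le C(f^{3/4}+f^2),\qquad \int f^{3/4}\le C\Big(\int(1+x^2)f\Big)^{3/4}.\label{log}
\end{gather}

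\noindent\textbf{Assumption (H2.1)} The function $\sigma:[0,T]\times\R\to[\sigma_-,\sigma_+]\subset(0,\infty)$ is Borel and smooth in $x$, and each of its $x$-derivatives is bounded.

\smallskip
This assumption is in force throughout. Let $m^*(t,\cdot)$ be the density of $X_t^*$, and put $g:=\sigma^2m^*$.

\begin{lemma}\label{target}
For $j=1,2$ and $r\ge1$ we have $\int|\partial_x^jm^*/m^*|^rm^*\le C_rt^{-jr/2}$. Moreover, $m^*$ is bounded away from zero on compact subsets of $(0,T]\times\R$.
\end{lemma}
\begin{proof}
The variables $(X_t^*-x_0)/\sqrt t$ are bounded in every Malliavin--Sobolev space. Their inverse Malliavin variances are bounded in every $L^r$, uniformly in $t$. Integration by parts \cite[Section 2.1]{Nu} gives $E[\varphi^{(j)}(X_t^*)]=E[\varphi(X_t^*)H_j]$ with $\|H_j\|_{L^r}\le C_rt^{-j/2}$. Thus $\partial_x^jm^*/m^*=(-1)^jE[H_j|X_t^*=x]$, which gives the first claim. The forward equation of \eqref{LV} is uniformly parabolic, in divergence form, with bounded coefficients. Its fundamental solution therefore has a Gaussian lower bound \cite{Ar}.
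\end{proof}

\noindent\textbf{Assumption (H2.2)} The process $V$ is positive and $\mathbb G$-adapted, and for some $\alpha\in(0,1)$,
$$E\Big[\|V^{1/2}\|_{C^\alpha[0,T]}^{8/\alpha}+\|V^{-1/2}\|_{C^\alpha[0,T]}^{8/\alpha}\Big]<\infty .$$

\begin{remark}\rm
By Fernique's theorem, (H2.2) holds whenever $\log V$ is a Gaussian process with H\"older continuous paths. This includes the lognormal SABR volatility, the multi-factor Bergomi models, and the rough Bergomi model \cite{BFG} with any Hurst index. It also holds for a Heston variance increased by any positive constant.
\end{remark}

We measure the variance on the scale $Z:=V^{1/2}-V^{-1/2}$. Write $V=\mathsf v(Z)$. Then $Z^2+2=V+V^{-1}$, and
\begin{equation}\label{vprime}
d\mathsf v/dz=2\mathsf v^{3/2}/(1+\mathsf v)\le\mathsf v .
\end{equation}

\begin{lemma}\label{U}
Under (H2.2), for every $\eps>0$ there is a $\mathbb G$-adapted process $U$ with Lipschitz paths such that $|Z-U|\le\eps$ and $E\|\dot U\|_\infty^4<\infty$.
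\end{lemma}
\begin{proof}
Let $\Upsilon$ be the $\alpha$-H\"older seminorm of $Z$, and put $Z_t=Z_0$ for $t<0$. For $j\ge0$ define
$$Z^{(j)}_t=2^j\int_{t-2^{-j}}^tZ_s\,ds,\qquad \Delta_j=Z^{(j+1)}-Z^{(j)},\qquad \eps_j=\eps(1-2^{-\alpha/2})2^{-j\alpha/2}.$$
Set $U=Z^{(0)}+\sum_j(\Delta_j-[\Delta_j]_{\eps_j})$. Then $|Z-U|\le\sum_j\eps_j=\eps$. We have $|\Delta_j|\le2\Upsilon2^{-j\alpha}$ and $|\dot\Delta_j|\le3\Upsilon2^{j(1-\alpha)}$. Only the indices with $2^{j\alpha/2}\le C_\eps\Upsilon$ contribute to $U$. Hence $|\dot U|\le C_\eps(1+\Upsilon)^{2/\alpha}$.
\end{proof}

\begin{lemma}\label{ode}
Let $H$ be locally absolutely continuous on $(0,T]$, let $A\ge0$, and let $t^2A$ and $t^2\mathcal R$ be integrable on $(0,T)$. Suppose that, almost everywhere,
$$-C_1/t\le H\le C_1(1/t+\sqrt A),\qquad \dot H\le-A+\mathcal R .$$
Then $\int_0^Tt^2A\,dt\le C(C_1,T)+2\int_0^Tt^2\mathcal R\,dt$.
\end{lemma}
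\begin{proof}
Since $tH$ is integrable, $s^2H(s)\to0$ along some sequence $s\downarrow0$. Hence
$$\int_0^Tt^2A\,dt\le-T^2H(T)+\int_0^T(2tH+t^2\mathcal R)\,dt.$$
Now use $2tH\le2C_1+2C_1^2+\frac12t^2A$.
\end{proof}

\section{The conditional density and its entropies}

We call a $\mathbb G$-adapted process $V$ \emph{simple} if it takes finitely many positive values and is constant on each interval $[t_j,t_{j+1})$ of a deterministic finite partition of $[0,T]$. In Sections 3--5, $V$ is simple, and (H2.2) is not assumed.

\begin{definition}\rm
A \emph{model} is a pair $(\lambda,X)$, where $\lambda$ is a bounded Borel function on $[0,T]\times\R$ and $X$ is an $\mathbb F$-adapted solution of
$$dX_t=-\tfrac12V_t\ell(t,X_t)\,dt+\sqrt{V_t\ell(t,X_t)}\,dW_t,\qquad X_0=x_0,\qquad \ell:=e^\lambda .$$
Let $\pi_t$ be the law of $X_t$ given $\G_T$, which is also its law given $\G_t$. The model is \emph{regular} if $\lambda(t,\cdot)$ is locally absolutely continuous for a.e.\ $t$ and
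$$\int_0^Tt^2(\I+\Lambda_0)\,dt<\infty,\qquad \I(t):=E[I(\pi_t)],\quad \Lambda_0(t):=E|\lambda'(t,X_t)|^2 .$$
\end{definition}

For a regular model, $\pi_t$ has a density $p$ for a.e.\ $(t,\omega)$. We put
$$q:=\ell p,\qquad m:=E[p],\qquad k:=E[Vp],\qquad w:=\ell k .$$
Thus $m$ is the density of $X_t$, and $k/m=E[V_t|X_t=\cdot\,]$. The model is \emph{calibrated} if $m=m^*$ and $w=g$ a.e. In that case $X$ solves \eqref{LSV}.

\begin{lemma}\label{lip}
If $\lambda$ is bounded and Lipschitz, the corresponding model is regular.
\end{lemma}

\begin{proposition}\label{calc}
Let $(\lambda,X)$ be regular and $J\subset[0,T]$ a closed interval. Let $\eta=\zeta^2$, where $\zeta$ is a $\mathbb G$-adapted process on $J$ with Lipschitz paths, and $\zeta,\dot\zeta$ are bounded. Put $p^\eta:=E[\eta p]$ and $w^\eta:=E[\eta Vq]$. Then the two entropies below have versions that are absolutely continuous on compact subsets of $J\setminus\{0\}$, and
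\begin{align}
\frac d{dt}E\Big[\eta\int p\log p\Big]&\le E\Big[\dot\eta\int p\log p\Big]+E\Big[\eta V\int\Big(-\frac\theta4\frac{|q'|^2}q+C_0\,q\,(1+|\lambda'|^2)\Big)\Big],\label{fine}\\
\frac d{dt}\int p^\eta\log p^\eta&=-\frac12\int\big((w^\eta)'+w^\eta\big)\frac{(p^\eta)'}{p^\eta}+\int E[\dot\eta p]\,(1+\log p^\eta).\label{coarse}
\end{align}
The constant $C_0$ depends only on $\rho_0$.
\end{proposition}

Both proofs are in Appendix A.1. Note that the correlation does not appear in \eqref{coarse}.

\section{Calibrated models for simple variance processes}

Let $V$ take the values $v_1,\dots,v_{n_0}\in[v_-,v_+]$, where $0<v_-<v_+$. In this section constants may depend on $V$. Put
$$\ell_-:=\sigma_-^2/v_+,\qquad\ell_+:=\sigma_+^2/v_-,\qquad\mu:=v_-\ell_-<\sigma_-^2 .$$
Let $\K_N$ be the set of $N$-Lipschitz functions from $[0,T]\times\R$ to $[\log\ell_-,\log\ell_+]$. Each $\lambda\in\K_N$ determines a unique model, which is regular.

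\begin{proposition}\label{simpleest}
There is a constant $C$, independent of $N$, such that for all $\lambda\in\K_N$,
$$\int_0^Tt^2\I\,dt\le C+C\iint t^2(w-\mu m)'\lambda' .$$
\end{proposition}
\begin{proof}
On $[t_j,t_{j+1}]$ apply \eqref{coarse} with $\eta=1_{\{V_{t_j}=v_i\}}$. Write $p_i=p^\eta$ and $q_i=\ell p_i$, so that $w^\eta=v_iq_i$ and $p_i'/p_i=q_i'/q_i-\lambda'$. For $H_1:=\sum_i\int p_i\log p_i$ we obtain
$$\dot H_1=-\frac12\sum_iv_iI(q_i)+\frac12\int(w'+w)\lambda' .$$
Since $\sum_iq_i=\ell m$,
$$\sum_iv_iI(q_i)\ge v_-I(\ell m)\ge\mu\int m\Big(\lambda'+\frac{m'}m\Big)^2\ge\frac\mu2\Lambda_0+\mu\int m'\lambda' .$$
Together with $|\int w\lambda'|\le C\sqrt{\Lambda_0}$ this gives
\begin{equation}\label{H1}
\dot H_1\le-\frac\mu8\Lambda_0+\frac12\int(w-\mu m)'\lambda'+C .
\end{equation}
The function $\int m\log m$ is continuous on $(0,T]$, by Proposition \ref{calc} with $\eta=1$. Also $-\log n_0\le H_1-\int m\log m\le0$. Hence the jumps of $H_1$ at the points $t_j$ are at most $\log n_0$ in size. We remove them by subtracting a bounded step function.

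For $H_2:=E\int p\log p$, inequality \eqref{fine} with $\eta=1$ gives $\dot H_2\le-c\,\I+C\Lambda_0+C$. Add a small multiple of it to \eqref{H1}, so that the term $C\Lambda_0$ is absorbed. By \eqref{ent}, both entropies lie between $-C$ and $C(1+\sqrt\I)$. Lemma \ref{ode} completes the proof.
\end{proof}

\begin{theorem}\label{simple}
For every simple $V$ there is a regular calibrated model.
\end{theorem}
\begin{proof}
\textbf{Step 1. A variational inequality.} Put $\Gamma^*:=(\sigma^2-\mu)m^*$. For $\lambda,\phi\in\K_N$ define, with $w$ and $m$ belonging to the model of $\lambda$,
$$\mathcal E(\lambda,\phi):=\iint t^2(w-\mu m-\Gamma^*)(\lambda-\phi).$$
The set $\K_N$ is convex, and compact for locally uniform convergence. The function $\mathcal E$ is affine in $\phi$ and vanishes for $\phi=\lambda$. It is continuous in $\lambda$, by the stability of Lipschitz SDEs and the identity $\int(w-\mu m)\varphi=E[(V_t\ell(t,X_t)-\mu)\varphi(X_t)]$. Under exactly these conditions, Ky Fan's minimax inequality \cite{Fa} provides $\lambda_N\in\K_N$ with
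\begin{equation}\label{VI}
\mathcal E(\lambda_N,\phi)\le0\qquad\text{for all }\phi\in\K_N .
\end{equation}
We mark the objects of this model with the index $N$.

Take $\phi(t,x)=\frac12(\lambda_N(t,x+h)+\lambda_N(t,x-h))$, which belongs to $\K_N$, and put $\Xi=w_N-\mu m_N-\Gamma^*$. Then \eqref{VI} reads
$$\iint t^2\big(\Xi(t,x+h)-\Xi(t,x)\big)\big(\lambda_N(t,x+h)-\lambda_N(t,x)\big)\le0 .$$
By regularity, $t^2\Xi'$ is integrable. Divide by $h^2$ and let $h\to0$. Since $\|(\Gamma^*)''\|_1\le C/t$ by Lemma \ref{target}, we obtain
$$\iint t^2(w_N-\mu m_N)'\lambda_N'\le-\iint t^2(\Gamma^*)''\lambda_N\le C .$$
Proposition \ref{simpleest} now gives
\begin{equation}\label{IN}
\sup_N\int_0^Tt^2\I_N\,dt<\infty .
\end{equation}

\textbf{Step 2. Convergence of $\lambda_N$.} We have $\|m_N'\|_1+\|k_N'\|_1\le C\sqrt{\I_N}$. By Lemma \ref{compact}, along a subsequence, $m_N\to m$ and $k_N\to k$ in $L^1((0,T)\times\R)$. Clearly $v_-m\le k\le v_+m$. Put
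$$\Gamma:=\Gamma^*+\mu m>0,\qquad \ell=e^\lambda:=\min\{\max\{\Gamma/k,\ell_-\},\ell_+\},\qquad w:=\ell k,$$
with $\ell=\ell_+$ where $k=0$. For a fixed $\phi\in\bigcup_N\K_N$, \eqref{VI} yields
$$\limsup_N\iint t^2(\ell_Nk-\Gamma)(\lambda_N-\lambda)\le C\iint(k+\Gamma)|\phi-\lambda| .$$
The right side can be made arbitrarily small by mollifying $\lambda$. By the definition of $\ell$, we have $(\ell k-\Gamma)(\lambda_N-\lambda)\ge0$ pointwise. Subtracting, we find
$$\iint t^2k\,(\ell_N-\ell)(\lambda_N-\lambda)\to0 .$$
Thus $\lambda_N\to\lambda$ in $m\,dx\,dt$-measure, and $w_N\to w$ in $L^1$.

\textbf{Step 3. The truncation is inactive.} Put $u:=m-m^*$, so that $\Gamma=g+\mu u$. There are three cases.
\begin{itemize}
\item If $w=\Gamma$, then $w-g=\mu u$.
\item If $w<\Gamma$, then $\ell=\ell_+$ and $w\ge\sigma^2m$. Hence $\sigma^2u\le w-g<\mu u$.
\item If $w>\Gamma$, then $\ell=\ell_-$ and $w\le\sigma^2m$. Hence $\mu u<w-g\le\sigma^2u$.
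\end{itemize}
Since $\mu<\sigma^2$, in each case $w-g=bu$, with a measurable $b$ taking values in $[\mu,\sigma_+^2]$.

Let $\Psi(t,x):=\int_{-\infty}^xu(t,y)\,dy$. Passing to the limit in the Fokker--Planck equations of $X^N$ and subtracting that of $X^*$, we get
$$\dot\Psi=\tfrac12\big((b\Psi')'+b\Psi'\big).$$
By \eqref{sup}, \eqref{IN} and Lemma \ref{target}, $u\in L^2((s,T)\times\R)$ for every $s>0$. Moreover, for a.e.\ $t$,
$$\|\Psi(t)\|_2^2\le\|\Psi(t)\|_1\le\int|x-x_0|(m+m^*)\le C\sqrt t .$$
So $\Psi\in L^2(s,T;H^1)$ and $\dot\Psi\in L^2(s,T;H^{-1})$, and
$$\frac d{dt}\|\Psi\|_2^2=\int b(\Psi\Psi'-|\Psi'|^2)\le\frac{\sigma_+^2}4\|\Psi\|_2^2 .$$
Gronwall's lemma with $s\downarrow0$ gives $\Psi=0$. Therefore $m=m^*$ and $w=g$.

\textbf{Step 4. The limit model.} We have $I(k_N)\le v_+\I_N$, so $\int_0^Tt^2I(k)\,dt<\infty$ by lower semicontinuity. Since $\lambda=\log(g/k)$ and $k\ge v_-m^*$, it follows that $\iint t^2m^*|\lambda'|^2<\infty$. For $L:=\sqrt\ell$ and $|x|,|y|\le R$ we then have
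$$|L(t,x)-L(t,y)|^2\le|x-y|\,\|L'(t,\cdot)\|_{L^2(-R,R)}^2,$$
and the last factor is integrable on every $(s,T)$, $s>0$. Also $\iint m_N|\sqrt{\ell_N}-L|^2\to0$. By Lemma \ref{stable}, $X^N$ converges uniformly in probability to a process $X$ such that $(\lambda,X)$ is a model.

Along a subsequence, $\pi_t^N\to\pi_t$ weakly, almost surely. Fatou's lemma and \eqref{IN} give $\int_0^Tt^2\I\,dt<\infty$. The functions $m$ and $k$ of this model are the limits found in Step 2. Hence it is regular and calibrated.
\end{proof}

\section{A uniform estimate for calibrated models}

Let $(\lambda,X)$ be a regular calibrated model for a simple $V$. Put
$$\nu:=\frac V{1+V},\qquad D:=E\int\nu\,\frac{|q'|^2}q,\qquad\Lambda:=\int E[\nu q]\,|\lambda'|^2 .$$

\begin{proposition}\label{uniform}
There is $\eps\in(0,\frac12]$, depending only on $\rho_0$, with the following property. Let $U$ be a $\mathbb G$-adapted process with Lipschitz paths, such that $U$ and $\dot U$ are bounded and $|Z-U|\le\eps$. Put $\Theta:=V+V^{-1}+|\dot U|$ and suppose that $E\Theta_t^4\le\mathsf M$ for a.e.\ $t$. Then
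$$\int_0^Tt^2(D+\Lambda)\,dt\le C,$$
where $C$ depends only on $\mathsf M,\rho_0,\sigma,x_0$ and $T$.
\end{proposition}

\begin{proof}
Numbered constants and $c_1$ depend at most on $\rho_0$, and in particular not on $\eps$. The letter $C$ may also depend on $\eps$ and on the quantities in the statement. We write $\ell(X)$ for $\ell(t,X_t)$. Calibration and Jensen's inequality give
\begin{equation}\label{ellmom}
\ell(X)+\ell(X)^{-1}\le C\,E[\Theta|X],\qquad E\int Vq=\int g\le\sigma_+^2 .
\end{equation}
By \eqref{vprime}, if $|Z-z|\le2\eps$ and $v=\mathsf v(z)$, then
\begin{equation}\label{close}
e^{-1}V\le v\le eV,\qquad (V-v)^2\,\frac{1+v}{v^2}\le C_1^2\eps^2\,\nu .
\end{equation}

\textbf{Step 1. The entropy of $p$.} Let $\chi:=1/(1+\mathsf v(U))$. Then $\chi\le1$, $|\dot\chi|\le|\dot U|$ and $\nu/e\le\chi V\le e\nu$. Put $H_2:=E[\chi\int p\log p]$. Since $p=\nu q/(\nu\ell)$,
$$-\log2-\int|x|p\le\int p\log p\le\|\nu q\|_\infty^{1/2}+\int|\lambda|p+|\log\nu| .$$
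By \eqref{sup} and \eqref{ellmom}, $E\|\nu q\|_\infty\le\sigma_+\sqrt D$. Hence the norm of $\int p\log p$ in $L^2(\Omega)$ is at most $C(1+D^{1/4})$, and $-C\le H_2\le C(1+D^{1/4})$. Applying \eqref{fine} with $\eta=\chi$ and using Young's inequality, we obtain
\begin{equation}\label{H2}
\dot H_2\le-c_1D+C_2\Lambda+C .
\end{equation}

\textbf{Step 2. The tested densities.} For $i\in\mathbb Z$ let
$$\zeta_i:=\cos\Big(\frac\pi2\Big(\frac U\eps-i\Big)\Big)1_{\{|U/\eps-i|<1\}},\qquad\eta^i:=\zeta_i^2,\qquad v_i:=\mathsf v(i\eps).$$
Then $\sum_i\eta^i=1$ and $|\dot\eta^i|\le\frac\pi\eps|\dot U|\zeta_i$. At each $(t,\omega)$ at most two of the $\zeta_i$ are nonzero, and for these \eqref{close} holds with $v=v_i$. As $U$ is bounded, all sums over $i$ are finite. Define
$$p_i:=E[\eta^ip],\quad q_i:=\ell p_i,\quad w_i:=E[\eta^iVq],\quad s_i:=\frac{q_i'}{q_i},\quad r_i:=\frac{p_i'}{p_i}.$$
Then $s_i-r_i=\lambda'$ where $p_i>0$. With $\gamma_i:=1+1/v_i$, we consider
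$$H_1:=\sum_i\gamma_i\int p_i\log p_i,\qquad D_1:=\sum_i\int q_i\,(v_is_i^2+r_i^2).$$
We have $|\lambda'|^2\le2(s_i^2+r_i^2)$ where $p_i>0$, and $E[\nu q]\le e\sum_i\min(v_i,1)q_i$. Therefore
\begin{equation}\label{LamD}
\Lambda\le2e\,D_1 .
\end{equation}

Write $w_i'=v_iq_is_i+e_i$, where $e_i:=E[\eta^i(V-v_i)q']$. Since $\sum_iw_i=g$ and $\sum_iq_ir_i=\ell m'$,
\begin{align*}
\sum_iw_i'r_i&=\sum_i(v_iq_is_i^2+e_is_i)-g'\lambda',\\
\sum_i\frac{w_i'r_i}{v_i}&=\sum_i\Big(q_ir_i^2+\frac{e_ir_i}{v_i}\Big)+\ell m'\lambda' .
\end{align*}
So \eqref{coarse} gives
\begin{equation}\label{H1id}
\dot H_1=-\tfrac12D_1-\tfrac12J_1+\tfrac12J_2-\tfrac12J_3+J_4,
\end{equation}
where
\begin{align*}
J_1&:=\sum_i\int e_i\Big(s_i+\frac{r_i}{v_i}\Big),&J_2&:=\int(g'-\ell m')\lambda',\\
J_3&:=\sum_i\gamma_i\int w_ir_i,&J_4&:=\sum_i\gamma_i\int E[\dot\eta^ip](1+\log p_i).
\end{align*}

\textbf{Step 3. The four error terms.} By the Cauchy--Schwarz inequality, $e_i^2\le q_i\,E[\eta^i(V-v_i)^2|q'|^2/q]$. Hence, by \eqref{close},
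$$|J_1|\le\sqrt{D_1}\,\Big(\sum_i\frac{1+v_i}{v_i^2}\int\frac{e_i^2}{q_i}\Big)^{1/2}\le C_1\eps\sqrt{D_1D}.$$

For $J_2$ we use $m=m^*$. We have $|g'-\ell m'|\le Cm(1+\ell)(1+|m'/m|)$ and $E[\nu q]=m\,\ell\,E[\nu|X=\cdot\,]$. Also $1/E[\nu|X]\le E[\Theta|X]$. By \eqref{ellmom} and Lemma \ref{target},
$$\int\frac{(g'-\ell m')^2}{E[\nu q]}\le C\,E\Big[E[\Theta|X]^2\Big(1+\Big|\frac{m'}m(X)\Big|\Big)^2\Big]\le\frac Ct .$$
Thus $|J_2|\le C\sqrt{\Lambda/t}\le C\sqrt{D_1/t}$.

Since $\gamma_iw_i\le e(1+v_i)q_i$, we have $|J_3|\le C\big(E[(1+V)^2\ell(X)]\big)^{1/2}\sqrt{D_1}\le C\sqrt{D_1}$.

Finally let $Q:=\sum_i\int p_i(1+|\log p_i|)^2$. By \eqref{sup} and Lemma \ref{target}, $\sum_i\int p_i^2\le\int m^2\le Ct^{-1/2}$. By H\"older's inequality,
$$\sum_i\int p_i^{3/4}\le\Big(\sum_i\int(1+x^2+i^2)p_i\Big)^{3/4}\Big(\sum_i\int(1+x^2+i^2)^{-3}\Big)^{1/4}\le C,$$
because $E[X^2+Z^2]\le C$. So \eqref{log} gives $Q\le Ct^{-1/2}$. Consequently
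$$|J_4|\le\frac\pi\eps\Big(E\Big[\dot U^2\sum_i\gamma_i^21_{\{\zeta_i>0\}}\Big]\Big)^{1/2}\sqrt Q\le Ct^{-1/4}.$$
In the same way, $|H_1|\le Ct^{-1/4}$.

\textbf{Step 4. Conclusion.} Insert these bounds in \eqref{H1id}. Young's inequality and \eqref{LamD} give
\begin{equation}\label{H1final}
\dot H_1\le-\tfrac14D_1+C_1^2\eps^2D+\frac Ct\le-\frac1{8e}\Lambda+C_1^2\eps^2D+\frac Ct .
\end{equation}
Choose first $\kappa:=1/(16eC_2)$, and then $\eps\le\frac12$ with $C_1^2\eps^2\le\kappa c_1/2$. By \eqref{H2} and \eqref{H1final},
$$\frac d{dt}(H_1+\kappa H_2)\le-\frac1{16e}\Lambda-\frac{\kappa c_1}2D+\frac Ct .$$
The function $t^2(D+\Lambda)$ is integrable because the model is regular. Lemma \ref{ode} now applies.
\end{proof}

\begin{remark}\rm
The constant $C_2$ contains the It\^o correction of the law-dependent noise coefficient. It may be arbitrarily large, since its only effect is to make $\eps$ smaller. This is the counterpart of the arbitrary Lipschitz constant in \cite{BLX}.
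\end{remark}

\section{The calibrated LSV model}

We return to a general variance process and prove the main result.

\begin{theorem}\label{main}
Assume (H2.1), (H2.2) and $|\rho|\le\rho_0<1$. Then there are a Borel function $L\ge0$ and a continuous $\mathbb F$-adapted process $X$ such that
$$dX_t=-\tfrac12L^2(t,X_t)V_t\,dt+L(t,X_t)\sqrt{V_t}\,dW_t,\qquad X_0=x_0,$$
and
$$L^2(t,X_t)\,E[V_t|X_t]=\sigma^2(t,X_t)\qquad dt\,dP\text{-a.e.}$$
Thus \eqref{LSV} has a strong solution. For every $t\in[0,T]$, $X_t$ has the same law as $X_t^*$, and $e^X$ is a martingale. Moreover, $L$ and $L'$ belong to $L^{3/2}((s,T)\times(-R,R))$ for all $s,R>0$.
\end{theorem}

\begin{proof}
\textbf{Step 1. Approximation of $V$.} Take $\eps$ from Proposition \ref{uniform}, and $U$ from Lemma \ref{U} with $|Z-U|\le\eps/2$. Let $\tau_n$ be the first time $t$ at which $|U_t|$, or the Lipschitz constant of $U$ on $[0,t]$, exceeds $n$. Put $U^n:=U_{\cdot\wedge\tau_n}1_{\{|U_0|\le n\}}$. Then $|U^n|\le n$ and $|\dot U^n|\le n$, and almost surely $U^n=U$ for large $n$.

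Choose a partition of mesh at most $\eps/(4n)$. On $[t_j,t_{j+1})$ let $Z^n$ be the number
$$U^n_{t_j}+[Z_{t_j}-U^n_{t_j}]_{\eps/2}$$
rounded down to a multiple of $\eps/(4n)$. Then $V^n:=\mathsf v(Z^n)$ is simple, $|Z^n-U^n|\le\eps$, and $V^n\to V$ almost surely at every time. Furthermore,
$$\Theta^n:=V^n+(V^n)^{-1}+|\dot U^n|\le C\big(\|V+V^{-1}\|_\infty+\|\dot U\|_\infty\big)\in L^4(\Omega).$$
Theorem \ref{simple} gives a regular calibrated model $(\lambda_n,X^n)$ for $V^n$. By Proposition \ref{uniform} and \eqref{ellmom}, with $C$ independent of $n$,
\begin{equation}\label{final}
\int_0^Tt^2(D_n+\Lambda_n)\,dt\le C,\qquad \int m^*(\ell_n^4+\ell_n^{-4})\le C .
\end{equation}
In particular, $\Sigma^n_t:=(V^n_t\ell_n(t,X_t^n))^{1/2}$ satisfies $E|\Sigma_t^n|^4\le C$.

\textbf{Step 2. The leverage function.} Omitting the index $n$ on the right, we have
$$\|k_n'\|_1\le E\int V|p'|\le\Big(E\int\nu q\Big|\frac{p'}p\Big|^2\Big)^{1/2}\Big(E\Big[\frac{V(1+V)}{\ell(X)}\Big]\Big)^{1/2}\le C\sqrt{D+\Lambda}.$$
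By Lemma \ref{compact}, along a subsequence, $k_n\to k$ in $L^1$ and a.e. Hence
$$L_n:=\sqrt{\ell_n}=\sqrt{g/k_n}\ \longrightarrow\ L:=\sqrt{g/k}\qquad\text{a.e.}$$
By \eqref{final}, $L$ is finite and positive a.e., it belongs to $L^8(m^*dx\,dt)$, and $L_n\to L$ in $L^4(m^*dx\,dt)$.

Let $\bar\nu_n(t,x):=E[\nu^n_t|X_t^n=x]$. Then $\Lambda_n=4\int m^*\bar\nu_n|L_n'|^2$, and so
$$\int m^*|L_n'|^{3/2}\le\Lambda_n^{3/4}\Big(\int m^*\bar\nu_n^{-3}\Big)^{1/4}\le C\Lambda_n^{3/4}.$$
The lower bound of Lemma \ref{target} shows that $L'\in L^{3/2}((s,T)\times(-R,R))$. We choose $L(t,\cdot)$ continuous for a.e.\ $t$.

\textbf{Step 3. Convergence of the processes.} Fix $s,R>0$. Let $M(t,\cdot)$ be the uncentred maximal function of $|L'(t,\cdot)|1_{[-R,R]}$. By the Hardy--Littlewood inequality, $M\in L^{3/2}((s,T)\times\R)$. For $|x|,|y|\le R$, Young's inequality gives
$$|L(t,x)-L(t,y)|^2\le|x-y|\,M(t,x)\big(L(t,x)+L(t,y)\big)\le|x-y|\big(F(t,x)+F(t,y)\big),$$
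where $F:=2(M^{3/2}+L^3)$. Every $X^n_t$ has the density $m^*(t,\cdot)$, which is bounded for $t\ge s$. Hence $E\int_s^TF(t,X_t^n)\,dt$ is finite and independent of $n$. Moreover,
$$\Sigma^n-\sqrt V\,L(\cdot,X^n)=\sqrt{V^n}\,(L_n-L)(\cdot,X^n)+\big(\sqrt{V^n}-\sqrt V\big)L(\cdot,X^n)\to0$$
in $L^2(dt\,dP)$, by H\"older's inequality. Lemma \ref{stable} shows that $X^n$ converges uniformly in probability to a solution $X$ of the stated SDE.

The law of $X_t$ is that of $X^*_t$ for a.e.\ $t$, and then for all $t$ by continuity. For bounded continuous $\varphi$,
$$E\int_0^TV_t\varphi(t,X_t)\,dt=\lim_n\iint k_n\varphi=\iint k\varphi .$$
So $E[V_t|X_t=\cdot\,]=k/m^*=\sigma^2/L^2$ a.e. Finally, $e^X$ is a positive local martingale with $Ee^{X_t}=Ee^{X_t^*}=e^{x_0}$, hence a martingale.
\end{proof}

\begin{remark}\rm
We do not prove uniqueness of $L$ or convergence of the particle method. The theorem excludes $|\rho|=1$ and variances that reach zero. It also does not cover jumps of $V$ at random times, so it does not contain the regime-switching result of \cite{JZ}.
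\end{remark}

\appendix
\section{Appendix}
\subsection{The proofs of Lemma \ref{lip} and Proposition \ref{calc}}

Let $K(x):=\frac2\pi(1+x^2)^{-2}$ and $K_h:=h^{-1}K(\cdot/h)$ for $0<h\le1$. A superscript $h$ denotes convolution with $K_h$. We have $|K_h'|+|K_h''|\le C_hK_h$ and $|xK_h'(x)|\le4K_h(x)$. Put $a:=V\ell$.

Apply It\^o's formula to $K_h(x-X_t)$ and condition on $\G_T$. The integral with respect to $\bar B$ drops out, and
\begin{equation}\label{moll}
d\pi^h=\tfrac12(\partial_{xx}+\partial_x)(a\pi)^h\,dt-\rho\,\partial_x(\sqrt a\,\pi)^h\,dB .
\end{equation}
Here $\pi^h>0$, and both coefficients are bounded by $C_h\pi^h$. We may therefore apply It\^o's formula to $\eta\,\pi^h\log\pi^h$ and integrate in $x$, with integrability provided by \eqref{log}. After an integration by parts the martingale part has a bounded integrand. Thus
\begin{equation}\label{mollent}
\begin{split}
\frac d{dt}E\Big[\eta\int\pi^h\log\pi^h\Big]={}&E\Big[\dot\eta\int\pi^h\log\pi^h\Big]\\
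&+\frac12E\Big[\eta\int\frac{\rho^2|\partial_x(\sqrt a\pi)^h|^2-\big(\partial_x(a\pi)^h+(a\pi)^h\big)\partial_x\pi^h}{\pi^h}\Big].
\end{split}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lip}]
If $\lambda$ is Lipschitz, the bound on $xK_h'$ gives, uniformly in $h$,
$$|\partial_x(a\pi)^h-a\,\partial_x\pi^h|+|\partial_x(\sqrt a\pi)^h-\sqrt a\,\partial_x\pi^h|\le C\pi^h .$$
Since $\rho^2\le1-\theta$, \eqref{mollent} with $\eta=1$ yields $\frac d{dt}E\int\pi^h\log\pi^h\le-c\,E[I(\pi^h)]+C$. By \eqref{ent} and Lemma \ref{ode}, $\int_0^Tt^2E[I(\pi^h)]\,dt$ is bounded uniformly in $h$. Let $h\to0$ and use lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{calc}]
We use the following fact. If $f\ge0$ is integrable, $F=0$ on $\{f=0\}$, and $\int F^2/f<\infty$, then
\begin{equation}\label{quot}
(F^h)^2/f^h\le(F^2/f)^h,\qquad F^h/\sqrt{f^h}\to F/\sqrt f\quad\text{in }L^2 .
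\end{equation}
The inequality is Cauchy--Schwarz. The convergence holds a.e., and it holds in $L^2$ because the dominating functions $(F^2/f)^h$ converge in $L^1$.

Integrate \eqref{mollent} over a compact subinterval of $J\setminus\{0\}$. By regularity, \eqref{quot} applies with $f=p$ and with $F$ equal to $p'$, $ap$, $(ap)'$ or $(\sqrt ap)'$. It also provides an integrable majorant in $(t,\omega)$. The entropies converge by \eqref{log}, with the majorant $C(1+\int x^2p+\sqrt{I(p)})$. With $s:=q'/q$ we have
$$p'/p=s-\lambda',\qquad (ap)'=Vqs,\qquad |(\sqrt ap)'|^2/p=Vq(s-\lambda'/2)^2.$$
Hence the last integrand in \eqref{mollent}, including the factor $\frac12$, converges to
$$\tfrac12Vq\big\{\rho^2(s-\lambda'/2)^2-(s+1)(s-\lambda')\big\}\le Vq\big\{-\tfrac\theta4s^2+C_0(1+|\lambda'|^2)\big\}.$$
This proves \eqref{fine}.

Next multiply \eqref{moll} by $\eta$ and take expectations. Since $\eta$ is adapted and of finite variation, the stochastic integral contributes nothing, and
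$$\partial_t(p^\eta)^h=\tfrac12(\partial_{xx}+\partial_x)(w^\eta)^h+(E[\dot\eta p])^h .$$
As $|\dot\eta|\le C\sqrt\eta$, we have $|(E[\dot\eta p])^h|\le C((p^\eta)^hm^h)^{1/2}$. Thus $\sqrt{(p^\eta)^h}$ is Lipschitz in $t$, and the chain rule gives \eqref{coarse} for the mollified functions.

The first term on the right of \eqref{coarse} passes to the limit by \eqref{quot} with $f=p^\eta$. Indeed, $w^\eta\le Cp^\eta$ and
$$\frac{|(p^\eta)'|^2+|(w^\eta)'|^2}{p^\eta}\le C\,E\Big[\frac{|p'|^2}p+\frac{|q'|^2}q\Big].$$
The integrands of the entropy and of the second term are bounded by $C((m^h)^{3/4}+(m^h)^2)$. This majorant converges in $L^1(\R)$, and its integral is at most $C(1+\sqrt\I)$. This proves \eqref{coarse}.
\end{proof}

\subsection{Compactness and stability}

In both lemmas the processes $X^n$ are $\mathbb F$-adapted and satisfy
$$dX^n=-\tfrac12(\Sigma^n)^2dt+\Sigma^ndW,\qquad X_0^n=x_0,\qquad E|\Sigma^n_t|^4\le C\ \text{ for a.e. }t.$$

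\begin{lemma}\label{compact}
Let $0\le V^n\to V$ in $L^2(dt\,dP)$. Suppose that $E[V^n_t;X_t^n\in dx]=k_n(t,x)\,dx$ and $\sup_n\int_0^Tt\|k_n'\|_1\,dt<\infty$. Then $(k_n)$ is relatively compact in $L^1((0,T)\times\R)$.
\end{lemma}
\begin{proof}
The mass of $k_n$ near $t=0$, near $t=T$ and for large $|x|$ is uniformly small. On $(s,T)\times\R$ we have $\|k_n-k_n^h\|_{L^1}\le Ch/s$. For fixed $h$,
$$\|k_n^h(t+\delta)-k_n^h(t)\|_1\le E|V^n_{t+\delta}-V^n_t|+C_h\sqrt\delta\,\|V^n_t\|_{L^2(\Omega)}.$$
The integral in $t$ of the right side tends to zero with $\delta$, uniformly in $n$. The Kolmogorov--Riesz theorem applies.
\end{proof}

\begin{lemma}\label{stable}
Let $V\ge0$ be adapted and right-continuous, with bounded paths. Let $L\ge0$ be Borel, and continuous in $x$ for a.e.\ $t$. Assume:

{\rm(i)} $\delta^n:=\Sigma^n-\sqrt V\,L(\cdot,X^n)\to0$ in $L^2(dt\,dP)$;

{\rm(ii)} for all $s,R>0$ there is $F\ge0$ such that $\sup_nE\int_s^TF(t,X_t^n)1_{\{|X_t^n|\le R\}}\,dt<\infty$ and
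$$|L(t,x)-L(t,y)|^2\le|x-y|(F(t,x)+F(t,y))\qquad\text{for a.e. }t\ge s\text{ and all }|x|,|y|\le R .$$
Then $X^n$ converges uniformly in probability to a solution of
$$dX=-\tfrac12VL^2(t,X)\,dt+\sqrt V\,L(t,X)\,dW,\qquad X_0=x_0.$$
\end{lemma}
\begin{proof}
Let $S^n:=e^{X^n}$, so that $dS^n=S^n\Sigma^ndW$, and put $\Delta:=S^n-S^{n'}$. For $R>|x_0|$ let $\tau$ be the minimum of $T$ and the first time at which $|X^n|$, $|X^{n'}|$ or $V$ exceeds $R$. Then $E|\Delta_{s\wedge\tau}|\le C_R\sqrt s$. On $(s,\tau)$,
$$\frac{d\langle\Delta\rangle}{dt}\le C_R\big(|\delta^n|^2+|\delta^{n'}|^2\big)+C_R|\Delta|\big(F(t,X^n)+F(t,X^{n'})+VL^2(t,X^n)\big).$$
Take the Yamada--Watanabe functions $\psi_j\in C^2(\R)$, which satisfy
$$|r|-\tfrac1j\le\psi_j(r)\le|r|,\qquad 0\le\psi_j''(r)\le\min\Big\{\frac2{j|r|},C_j\Big\}.$$
It\^o's formula, (i) and (ii) give
$$\limsup_{n,n'\to\infty}E|\Delta_\tau|\le C_R\sqrt s+\frac{1+C_{R,s}}j .$$
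Let $j\to\infty$ and then $s\to0$. By Doob's inequality, $\sup_{t\le\tau}|\Delta_t|\to0$ in probability. As $R\to\infty$, $P(\tau<T)\to0$ uniformly in $n$ and $n'$. Hence $(X^n)$ is Cauchy for uniform convergence in probability. Call its limit $X$.

By (i) and the continuity of $L(t,\cdot)$, $\Sigma^n\to\sqrt V\,L(\cdot,X)$ in measure. By the bound on the fourth moments, this convergence also holds in $L^2(dt\,dP)$. We may therefore pass to the limit in the equation.
\end{proof}

\end{document}
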